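\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{claim}{Claim}
\newtheorem*{cmc}{Coarse Menger's Conjecture}

\newcommand{\Ball}{\mathsf{Ball}}
\newcommand{\dist}{\mathsf{dist}}
\newcommand{\cov}{\mathsf{cov}}
\newcommand{\flux}{\mathsf{flux}}
\newcommand{\pin}{\mathsf{in}}
\newcommand{\pout}{\mathsf{out}}
\newcommand{\src}{\mathsf{src}}
\newcommand{\snk}{\mathsf{snk}}
\newcommand{\Oh}{\mathcal{O}}
\newcommand{\Pp}{\mathcal{P}}
\newcommand{\Ww}{\mathcal{W}}
\newcommand{\Bb}{\mathcal{B}}

\title{A coarse Menger's Theorem for all graphs,\\ with polylogarithmic radius}
\author{Claude}
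\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent The Coarse Menger's Conjecture asserted that if a graph has no $k$ $S$-$T$-paths pairwise at distance more than $d$, then $k-1$ balls of radius $\Oh(d)$ meet all $S$-$T$-paths. It is false even if the number of balls and their radius may depend arbitrarily on $k$ and $d$, and recent work has therefore turned to special graph classes. We prove that the conjecture holds in every $n$-vertex graph up to a polylogarithmic factor in the radius: $k-1$ balls of radius $\Oh(d\log^3k\log^9n)$ suffice. For every fixed $k$ we improve the radius to $\Oh(d\log n\,(\log\log n)^4)$, which is optimal up to the doubly logarithmic factor. We also prove the Coarse Grid Conjecture, likewise false as stated, with the latter radius.

The key ingredient is that every subgraph that is sparse at one scale can be simulated by a single fat minor. This also yields the Fat Minor Conjecture for doubling graphs.
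\end{abstract}

\section{Introduction}

Menger's Theorem~\cite{Menger} says that the only obstruction to $k$ disjoint paths between vertex sets $S$ and $T$ is a separator of size at most $k-1$. Much of the theory of Graph Minors rests on it. Coarse graph theory, as laid out by Georgakopoulos and Papasoglu~\cite{GP}, seeks metric versions of that theory, in which disjoint objects become distant objects and vertices become balls. Its first requirement is the following statement, proposed in~\cite{GP} and by Albrechtsen, Huynh, Jacobs, Knappe, and Wollan~\cite{AHJKW}. We give its strongest form.

\begin{cmc}
There is a constant $c$ such that for every graph $G$, all $S,T\subseteq V(G)$, and all integers $k,d\geq1$, either $G$ has $k$ $S$-$T$-paths pairwise at distance more than $d$, or at most $k-1$ balls of radius $cd$ meet all $S$-$T$-paths.
\end{cmc}

Nguyen, Scott, and Seymour disproved this~\cite{NSS0}. They later disproved the \emph{weak} form as well, in which the number of balls and the radius are arbitrary functions of $k$ and $d$~\cite{NSS4}. Their constructions led to counterexamples to two other central conjectures of~\cite{GP}: the Fat Minor Conjecture~\cite{DHIM} and the Coarse Grid Conjecture~\cite{AD}. The known positive results restrict either $k$ or the graph:
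\begin{itemize}[nosep]
\item The conjecture is true for $k=2$~\cite{AHJKW,GP}.
\item With a radius that may depend on $k$, $d$, and the class, it is true for graphs of bounded pathwidth and series-parallel graphs~\cite{DNSS}, and for hyperbolic graphs and Cayley graphs of finitely presented groups~\cite{Alb}.
\item The weak form was proved for graphs of bounded genus by Bla\v{z}ej, Pilipczuk, and Protopapas~\cite{BPP}, and for graphs excluding a minor by Liu~\cite{Liu}. For $d=1$ it holds in graphs of bounded degree~\cite{GKL,HNST}.
\item For $d=1$ and $n$-vertex graphs excluding a fixed biclique as an induced minor, Chudnovsky, Codsi, Ajaykrishnan, and Lokshtanov~\cite{CCAL} obtained $k\log^{\Oh(1)}n$ balls of radius $\Oh(\log n)$.
\end{itemize}
This leaves a basic question open: by how much does the conjecture fail in general graphs?

\paragraph{Our contribution.}
We show that it fails by no more than a polylogarithmic factor in the radius, with no loss in the number of balls. Throughout, $\log x$ means $\max(1,\log_2x)$.

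\begin{theorem}\label{thm:main}
There is a constant $c$ such that the following holds. Let $G$ be an $n$-vertex graph, $S,T\subseteq V(G)$, and $k,d\geq1$ be integers. Then either $G$ has $k$ $S$-$T$-paths pairwise at distance more than $d$, or at most $k-1$ balls of radius $c\,d\log^3k\log^9n$ meet all $S$-$T$-paths.
\end{theorem}

As we may assume $k\leq n$, the radius is $\Oh(d\log^{12}n)$ regardless of $k$. We did not optimize the exponent. Our second theorem has a nearly optimal dependence on $n$, and it needs only a bound on the size of balls.

\begin{theorem}\label{thm:approx}
There is a constant $c$ such that the following holds. Let $k,d\geq1$ be integers, $0<\varepsilon\leq1$, $N\geq1/\varepsilon$, and
\[R\geq c\,\varepsilon^{-5}\,d\,\log N\,\log^4(\varepsilon^{-1}\log N).\]
Let $G$ be a graph whose balls of radius $R$ have at most $N$ vertices, and let $S,T\subseteq V(G)$. Then either $G$ has $k$ $S$-$T$-paths pairwise at distance more than $d$, or at most $(1+\varepsilon)(k-1)$ balls of radius $R$ meet all $S$-$T$-paths.
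\end{theorem}

Take $N=n$. For fixed $\varepsilon$ and all $k$, the radius is $\Oh(d\log n\,(\log\log n)^4)$. Since $(1+1/k)(k-1)<k$, the choice $\varepsilon=1/k$ gives $k-1$ balls of radius $\Oh_k(d\log n\,(\log\log n)^4)$. The factor $\log n$ is necessary. Indeed, for every $a$, the graph in~\cite[Section~2]{NSS0} has $2^{\Oh(a)}$ vertices, no three $S$-$T$-paths pairwise at distance more than $2$, and no two balls of radius $a$ meeting all $S$-$T$-paths. Subdividing edges and adding isolated vertices to $S\cap T$ extends this to larger $d$ and $k$. Thus \emph{for all fixed $k\geq3$ and $d\geq2$, the optimal radius for $k-1$ balls is $(\log n)^{1+o(1)}$.}

The Coarse Grid Conjecture holds with the same loss. Fat minors are defined in Section~\ref{sec:prelim}.

\begin{theorem}\label{thm:grid}
For every $t\geq2$ there is a constant $c_t$ such that the following holds. Let $d\geq1$ be an integer and $R\geq c_t\,d\log N\,(\log\log N)^4$. Let $G$ be a graph whose balls of radius $R$ have at most $N$ vertices. Then either the $t\times t$ grid is a $d$-fat minor of $G$, or $G$ has a tree-decomposition in which every bag is covered by $t^{\Oh(1)}$ balls of radius $R$.
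\end{theorem}

Again one may take $N=n$, and by~\cite{AD} some dependence on $n$ is unavoidable. If balls of radius $R$ have at most $2^{R/\log^5R}$ vertices for all large $R$, then the hypotheses of Theorems~\ref{thm:approx} and~\ref{thm:grid} hold for some $R$ independent of $n$. So both conjectures hold, with a radius independent of $n$, in every class of graphs with such growth. This includes polynomial growth. For doubling graphs we even obtain the Fat Minor Conjecture, for every excluded graph (Corollary~\ref{cor:doubling}).

\section*{Overview of the approach}

Suppose that no $k-1$ large balls separate $S$ from $T$. The usual strategy, followed for instance in~\cite{DNSS}, adds one path at a time and loses a factor in the distance at each step. We find all the paths at once, by applying the classic Menger's Theorem in a suitable fat minor.

\paragraph{Skeletons.}
Call a subgraph \emph{sparse} if, at some scale $\ell$, its intersection with each ball can be covered by $m$ somewhat smaller balls. We prove that if $\ell$ is at least a large multiple of $m^2d$, then a single $d$-fat minor imitates all paths of the subgraph, up to an error of $\Oh(m\ell)$. It therefore suffices to find a sparse subgraph in which $S$ and $T$ still cannot be separated by few balls.

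\paragraph{Thinning.}
If we contract the parts of a partition into sets of moderate radius, then the classic theorem gives $k$ disjoint paths. We do this for several partitions, chosen so that each small ball meets on average at most $1+\varepsilon$ parts. The union of the resulting paths is sparse, and at least $k/(1+\varepsilon)$ small balls are needed to cut it. Repeating the step inside this union replaces most factors $\log n$ with $\log\log n$. This gives Theorems~\ref{thm:approx} and~\ref{thm:grid}.

The partitions come from the exponential shifts of Miller, Peng, and Xu~\cite{MPX}. The idea of passing from a fractional packing to a sparse subgraph is used for induced minors in~\cite{CCAL} and in the work cited there.

\paragraph{The exact number of balls.}
To get $k-1$ balls, the excess $\varepsilon$ must drop below $1/k$, and doing this directly costs a power of $k$. Instead we construct $\Oh(\log k)$ successive \emph{batches} of paths. The places where a batch carries almost a full unit of flow are locally arranged along a line, and the batch gives this line a direction. Paths of the next batch are made to join the line slightly upstream and to leave it slightly downstream. As a result, a ball of a separator can carry more than one unit of a batch only if it carried noticeably less than one unit of the previous batch. Summing with geometrically increasing weights cancels every excess except that of the first batch, whose relative weight is below $1/k$.

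\section{Preliminaries}\label{sec:prelim}

Graphs are finite, $[m]=\{1,\ldots,m\}$, and $\Oh(\cdot)$ hides absolute constants unless a subscript is shown. We fix a graph $G$ and an integer $d\geq1$. Our theorems can be applied to each component separately; in Theorems~\ref{thm:main} and~\ref{thm:approx} one takes $k-1$ to be the largest number of pairwise distant $S$-$T$-paths in the component. So we assume that $G$ is connected.

\paragraph{Distances.}
Distances, diameters, and balls $\Ball(x,r)=\{v:\dist(x,v)\leq r\}$ always refer to $G$, even when we work with a subgraph. A \emph{geodesic} is a shortest path of $G$. A family of vertices or subgraphs is \emph{$a$-scattered} if its members are pairwise at distance more than $a$. An \emph{$a$-net} of a vertex set $X$ is a maximal $a$-scattered subset of $X$; every vertex of $X$ is within distance $a$ of it. A subgraph $F$ is \emph{$(m,\ell)$-sparse} if every $\ell/3$-scattered subset of $V(F)$ has at most $m$ vertices in each ball of radius $4\ell$. A geodesic is $(\Oh(1),\ell)$-sparse, and the first parameter is subadditive under unions.

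\paragraph{Covers and quotients.}
For a subgraph $F$ and $S,T\subseteq V(G)$, let $\cov_r(F;S,T)$ be the least number of balls of radius $r$ that meet all $S$-$T$-paths contained in $F$. For a partition $\Pp$ of $V(F)$, the graph $F/\Pp$ is obtained by identifying each part to a vertex. Parts need not be connected. An $S$-$T$-path of $F/\Pp$ leads from a part meeting $S$ to a part meeting $T$. Menger's Theorem gives the following.

\begin{observation}\label{obs:quotient}
If every part of $\Pp$ lies in a ball of radius $r$, then $F/\Pp$ has $\cov_r(F;S,T)$ disjoint $S$-$T$-paths.
\end{observation}

\paragraph{Fat minors.}
A \emph{$d$-fat model} of a graph $Q$ consists of connected subgraphs $B_q\subseteq G$ for $q\in V(Q)$, the \emph{branch sets}, and $B_q$-$B_{q'}$-paths $P_{qq'}$ for $qq'\in E(Q)$, the \emph{branch paths}. Any two of these subgraphs must be at distance more than $d$, unless they correspond to an edge and one of its ends. If such a model exists, then $Q$ is a \emph{$d$-fat minor} of $G$, and so is every minor of $Q$. Disjoint connected subgraphs of $Q$ correspond to $d$-scattered connected subgraphs of $G$.

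\paragraph{Balanced separators.}
Given nonnegative weights on the vertices of a graph, a vertex set $Z$ is a \emph{balanced separator} if every component left after deleting $Z$ has at most half of the total weight. A graph of treewidth less than $w$ always has a balanced separator of size at most $w$. The next two results are used only for Theorem~\ref{thm:grid}.

\begin{proposition}[Chekuri and Chuzhoy~\cite{CC}]\label{prop:grid}
Graphs with no $t\times t$ grid minor have treewidth $t^{\Oh(1)}$.
\end{proposition}

\begin{proposition}[Abrishami et al.~{\cite[Theorem 1.1]{ACKPPR}}]\label{prop:sep}
Let $b\geq2$ and $r\geq0$ be integers. If every weighting of $V(G)$ has a balanced separator covered by $b$ balls of radius $r$, then $G$ has a tree-decomposition in which every bag is covered by $\Oh(b^2\log b)$ balls of radius $\Oh(rb^2\log b)$.
\end{proposition}

We also use the Lov\'asz Local Lemma~\cite{AS}: if each of finitely many events has probability at most $1/(eN)$ and is mutually independent of all but at most $N-1$ of the others, then with positive probability none of them occurs.

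\section{Skeletons of sparse subgraphs}

\begin{lemma}[Skeleton Lemma]\label{lem:skeleton}
Let $m\geq1$ and $\ell\geq200m^2d$ be integers, and let $Y\subseteq V(G)$ have at most $m$ vertices in each ball of radius $4\ell$. Then there are a graph $Q$, a $d$-fat model of $Q$, and a map $\psi\colon Y\to V(Q)$ such that:
\begin{enumerate}[label=\textup{\roman*)},nosep]
\item $y\in B_{\psi(y)}$ for every $y\in Y$;
\item all branch sets and branch paths have diameter at most $\ell$; and
\item if $y,y'\in Y$ and $\dist(y,y')\leq\ell$, then $Q$ has a $\psi(y)$-$\psi(y')$-path whose branch sets all lie in $\Ball(y,6m\ell)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $D=10d$. We first connect nearby vertices of $Y$ using scattered geodesics and a few short walks. The short walks are then gathered into branch sets.

\medskip\noindent\textbf{Step 1, strands and ties.}
Greedily color $Y$ with colors from $[m]$ so that distinct vertices at distance at most $4\ell$ get distinct colors. For $y$ of color $i$, let $W_y=\Ball(y,4i\ell)$. We grow a subgraph $H$, starting from the edgeless graph on $Y$. The vertices of $Y$ take turns in nondecreasing order of color. Everything added in the turn of $y$ will lie in $\Ball(y,2\ell)$ and be connected to $y$ in $H[W_y]$, the subgraph of $H$ induced by its vertices in $W_y$.

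In the turn of $y$, let $C$ denote the current component of $H[W_y]$ containing $y$. As long as some $y'\in Y\cap\Ball(y,\ell)$ is not in $C$, do the following. Take a geodesic $P$ from $y$ to $y'$. Let $b$ be its first vertex within distance $D$ of some $x\in V(H)\setminus V(C)$. Let $a$ be the last vertex of $P[y,b]$ within distance $D$ of $C$. Add to $H$ the walk formed by a shortest path from $C$ to $a$, the path $P[a,b]$, and a geodesic from $b$ to $x$.

The internal vertices of $P[a,b]$, if any, form a geodesic that we call a \emph{strand}. It is at distance more than $D$ from the previous graph $H$, so the family of all strands is $D$-scattered. The other edges of the added walk form at most two walks, called \emph{ties}. Each tie has at most $2D+1$ edges, and the ends of the strand lie on ties.

Every such step adds a vertex of $Y\cap\Ball(y,4\ell)$ to $C$. This is clear if $x\in Y$. Otherwise $x$ was added in the turn of some $y''$ with $\dist(y,y'')\leq4\ell$, and $y''\neq y$ because $x\notin C$. Then $y''$ has a smaller color than $y$, so $W_{y''}\subseteq W_y$. Hence $y''$ was in the same component of $H[W_y]$ as $x$, and it joins $C$ now. So each turn has at most $m$ steps.

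\medskip\noindent\textbf{Step 2, knots.}
Call the ties and the single vertices of $Y$ \emph{seeds}. A ball of radius $\ell$ meets at most $m(2m+1)\leq3m^2$ seeds. Initially, let each seed be a \emph{knot}. While two knots are at distance at most $D$, replace them with their union together with a shortest path between them.

A knot made of $j$ seeds is connected and has at most $j(3D+1)\leq31jd$ edges. By induction, $j\leq3m^2$ always holds. Indeed, a newly merged knot has $j\leq6m^2$, so it has at most $186m^2d\leq\ell$ edges and lies in a ball of radius $\ell$. Thus the final knots are $D$-scattered and have diameter at most $\ell/2$.

\medskip\noindent\textbf{Step 3, the model.}
A vertex is \emph{close} to a knot if it is within distance $d$ of it. No vertex is close to two knots. A \emph{link} is a subpath of a strand whose ends are close to different knots and whose internal vertices are close to none. Every link has length more than $8d$. Let the vertices of $Q$ be the knots, two being adjacent if some link has its ends close to them. Choose one such link $L_e$ for each $e\in E(Q)$.

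Let $P_e$ be $L_e$ without its first and last $3d$ edges. The branch set of a knot consists of the knot and, for each end $a$ of a chosen link that is close to it, a shortest path from $a$ to the knot and the $3d$ edges removed at that end. Let $\psi(y)$ be the knot containing $y$.

Each branch set is within distance $4d$ of its knot. So the branch sets are $2d$-scattered, and i) and ii) hold. The path $P_e$ is at distance more than $d$ from all knots. For $f\neq e$, the link $L_f$ either lies on a different strand than $L_e$, or lies on the same geodesic and shares no edge with $L_e$. In both cases $\dist(P_e,L_f)\geq3d$. Everything that $L_f$ contributes to the model is within distance $d$ of $L_f$, hence at distance at least $2d$ from $P_e$. So the model is $d$-fat.

For iii), take a $y$-$y'$-path in $H[W_y]$ and list its vertices that are close to a knot. A vertex of $H$ close to no knot lies in no seed, so it is an internal vertex of a strand and has no other edges in $H$. Therefore two consecutive listed vertices are adjacent or are joined by a subpath of a strand. As $D\geq2d+1$, they are close to the same knot or are the ends of a link. This gives a $\psi(y)$-$\psi(y')$-walk in $Q$ whose branch sets are within distance $4m\ell+d+\ell\leq6m\ell$ of $y$.
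\end{proof}

\begin{lemma}\label{lem:sparse}
Let $F$ be an $(m,\ell)$-sparse subgraph of $G$, where $\ell=1800m^2d$, and let $r=20m\ell$.
\begin{enumerate}[label=\textup{\roman*)},nosep]
\item For all $S,T\subseteq V(G)$, there is a $d$-scattered family of $\cov_r(F;S,T)$ $S$-$T$-paths in $G$.
\item For every $X\subseteq V(G)$ with $|X|\leq m$, there are a $d$-fat minor $Q$ of $G$ and a map $\psi\colon X\to V(Q)$ such that, for all $S,T\subseteq X$, the graph $Q$ has $\cov_r(F;S,T)$ disjoint $\psi(S)$-$\psi(T)$-paths.
\end{enumerate}
\end{lemma}

\begin{proof}
For i), let $Y$ be the union of $\ell/3$-nets of $V(F)$, $S\cap V(F)$, and $T\cap V(F)$. For ii), let $Y$ be the union of $X$ and an $\ell/3$-net of $V(F)$. Apply Lemma~\ref{lem:skeleton} with $3m$ in place of $m$.

Let $v_0,\ldots,v_j$ be an $S$-$T$-path in $F$. Choose $y_i\in Y$ within distance $\ell/3$ of $v_i$, with $y_0\in S$ and $y_j\in T$; if $j=0$, first list $v_0$ twice. Consecutive vertices $y_i$ are at distance at most $\ell$. So $Q$ has a walk from $\psi(S\cap Y)$ to $\psi(T\cap Y)$ whose branch sets are all within distance $18m\ell+\ell/3\leq r$ of the path. Consequently, every set separating $\psi(S\cap Y)$ from $\psi(T\cap Y)$ in $Q$ has size at least $\cov_r(F;S,T)$. Both assertions now follow from Menger's Theorem in $Q$.
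\end{proof}

A graph is \emph{$\lambda$-doubling} if, for every real $a>0$, each ball of radius $2a$ is covered by $\lambda$ balls of radius $a$. In such graphs the whole vertex set is sparse at every scale.

\begin{corollary}\label{cor:doubling}
Every connected $\lambda$-doubling graph is quasi-isometric to one of its $d$-fat minors, with constants depending only on $\lambda$ and $d$. In particular, if it excludes a graph $J$ as a $d$-fat minor, then it is quasi-isometric to a $J$-minor-free graph.
\end{corollary}

\begin{proof}
Let $m=\lambda^5$ and $\ell=200m^2d$. Lemma~\ref{lem:skeleton} applies to an $\ell/3$-net $Y$ of $V(G)$. Restrict $Q$ to the union of the paths given by iii). Each of these has $\Oh_\lambda(1)$ vertices, because its branch sets are $d$-scattered and lie in a ball of radius $\Oh_\lambda(d)$. Let $\varphi(v)=\psi(y)$ for a vertex $y\in Y$ nearest to $v$. Then adjacent vertices have images at distance $\Oh_\lambda(1)$ in $Q$, and every vertex of $Q$ is at distance $\Oh_\lambda(1)$ from an image. By ii), $\dist(v,v')\leq2\ell\cdot\dist_Q(\varphi(v),\varphi(v'))+2\ell$.
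\end{proof}

\section{Clustering}

A \emph{shift} on a nonempty set $Y\subseteq V(G)$ is a function $\delta\colon Y\to\mathbb{R}_{\geq0}$. The \emph{score} of $y\in Y$ at a vertex $v$ is $\delta(y)-\dist(y,v)$. The \emph{winner} at $v$ is a vertex of $Y$ with the highest score, with ties broken arbitrarily. A \emph{$\gamma$-contender} at $v$ is a vertex of $Y$ whose score is at least the highest score minus $\gamma$. Along an edge, each score changes by at most one. Along a geodesic towards $y$, the score of $y$ increases by exactly one per step. This implies the following.

\begin{observation}\label{obs:contender}
Let $y$ be the winner at $v$. If a $v$-$y$-geodesic meets $\Ball(x,a)$, then $y$ is a $2a$-contender at $x$. If $v\in Y$, then $\dist(v,y)\leq\delta(y)$.
\end{observation}

The tail estimate in the next proof is due to Miller, Peng, Vladu, and Xu~\cite{MPVX}. Combining random partitions with the Local Lemma is also a known device, see~\cite{GuKL}.

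\begin{lemma}[Clustering Lemma]\label{lem:cluster}
There is a constant $c_0\geq1$ such that the following holds. Let $0<p\leq1$, $\gamma\geq1$, and $N\geq\max(2,1/p)$. Put $M=\lceil c_0p^{-1}\log N\rceil$ and $\Lambda=\gamma M$. Let $\emptyset\neq Y\subseteq X\subseteq V(G)$. Suppose that every vertex of $X$ is within distance $\Lambda$ of $Y$, and every ball of radius $6\Lambda$ contains at most $N$ vertices of $X$. Then there are shifts $\delta_1,\ldots,\delta_M\colon Y\to[0,\Lambda]$ such that
\[\sum_{i\in[M]}(n_i(x)-1)\leq pM\qquad\text{for all }x\in X,\]
where $n_i(x)\geq1$ is the number of $\gamma$-contenders at $x$ under $\delta_i$.
\end{lemma}

\begin{proof}
Draw all values $\delta_i(y)$ independently from the exponential distribution with rate $p/(20\gamma)$. For $x\in X$, let $Y_x=Y\cap\Ball(x,3\Lambda)$, and let $n'_i(x)$ be the number of $\gamma$-contenders at $x$ when $\delta_i$ is restricted to $Y_x$.

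Fix $i$, $x$, and $1\leq j<|Y_x|$. Condition on the set of the $j$ best scoring vertices of $Y_x$ and on the shifts of the others, and let $\sigma$ be the best score among the others. The $j$ remaining scores are independent, each conditioned only on exceeding $\sigma$. By memorylessness, each is at most $\sigma+\gamma$ with probability at most $1-e^{-p/20}\leq p/20$. All of them must be at most $\sigma+\gamma$ if $n'_i(x)>j$. Hence $\Pr[n'_i(x)>j]\leq(p/20)^j$, and
\[\mathbb{E}\bigl[2^{n'_i(x)-1}\bigr]\leq1+\sum_{j\geq1}2^{j-1}(p/20)^j\leq e^{p/10}.\]

Call $x$ \emph{bad} if $\sum_i(n'_i(x)-1)>pM$, or $\delta_i(y)>\Lambda$ for some $i\in[M]$ and $y\in Y_x$. By Markov's inequality and the union bound, this has probability at most
\[e^{pM/10}2^{-pM}+MNe^{-pM/20}.\]
Since $pM\geq c_0\log N$ and $M\leq2c_0N^2$, this is at most $1/(eN)$ when $c_0$ is large. The event is mutually independent of the events for vertices outside $\Ball(x,6\Lambda)$. By the Local Lemma, in some outcome no vertex is bad. Then all shifts are at most $\Lambda$. At every $x\in X$ the highest score is at least $-\Lambda$, while vertices outside $Y_x$ score less than $-2\Lambda\leq-\Lambda-\gamma$. Thus $n_i(x)=n'_i(x)$.
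\end{proof}

\section{Thinning}

A \emph{demand} is a triple $(S,T,\kappa)$ with $S,T\subseteq V(G)$ and $\kappa\in\mathbb{N}$. A quotient $F/\Pp$ \emph{satisfies} it if $F/\Pp$ has $\kappa$ disjoint $S$-$T$-paths.

\subsection{The Thinning Lemma}

\begin{lemma}[Thinning Lemma]\label{lem:thin}
For all $0<p\leq1$ and $N\geq\max(2,1/p)$ there is an integer $M=M(N,p)=\Oh(p^{-1}\log N)$ such that the following holds. Let $\ell\geq3$ and $r\geq4\ell$ be integers. Let $F$ be a subgraph of $G$ such that every $\ell/3$-scattered subset of $V(F)$ has at most $N$ vertices in each ball of radius $60rM$. Then there are partitions $\Pp_1,\ldots,\Pp_M$ of $V(F)$, with every part in a ball of radius $9rM$, that have the following property.

Let $\emptyset\neq I\subseteq[M]$, and consider $h$ demands that are satisfied by $F/\Pp_i$ for all $i\in I$. Then $G$ has a subgraph $F'$ such that:
\begin{enumerate}[label=\textup{\roman*)},nosep]
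\item $\cov_r(F';S,T)\geq\kappa/(1+pM/|I|)$ for each of the demands $(S,T,\kappa)$; and
\item for $\ell\leq a\leq r$, every $\ell/3$-scattered subset of $V(F')$ has $\Oh(hMa/\ell)$ vertices in each ball of radius $a$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $F$ is nonempty. Let $N'=c'N^4$ and $M=\lceil c_0p^{-1}\log N'\rceil$, where the constant $c'$ is large enough that $N^2(8M+1)\leq N'$. Put $\Lambda=8rM$. Let $Y$ be an $\ell/3$-net of $V(F)$. For every ordered pair of vertices of $Y$ at distance at most $\Lambda$, possibly equal, fix a geodesic between them and mark every $r$-th vertex on it, starting with the first. Let $X\supseteq Y$ be the set of marked vertices. A ball of radius $7\Lambda$ has at most $N$ vertices of $Y$, so a ball of radius $6\Lambda$ has at most $N^2(8M+1)$ vertices of $X$. Apply Lemma~\ref{lem:cluster} with $N'$ and $\gamma=8r$.

For $v\in V(F)$, fix a nearest vertex $\hat v\in Y$. The \emph{$i$-center} of $v$ is the winner at $\hat v$ under $\delta_i$. The \emph{$i$-spoke} of $v$ is a geodesic from $v$ to $\hat v$ followed by the fixed geodesic from $\hat v$ to the $i$-center. Let $\Pp_i$ group the vertices of $F$ by their $i$-centers. Each part is within distance $\Lambda+\ell/3\leq9rM$ of its center.

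Suppose that $\Ball(x,r)$ meets some spoke. Then there is $x'\in X$ with $\dist(x,x')\leq2r$. If an $i$-spoke meets $\Ball(x,r)$, then its second geodesic meets $\Ball(x',4r)$. By Observation~\ref{obs:contender}, its center is an $8r$-contender at $x'$. Therefore:
\begin{quote}
$(\ast)$ For each ball of radius $r$, there are at most $|I|+pM$ pairs $(i,y)$ with $i\in I$ such that an $i$-spoke with center $y$ meets the ball.
\end{quote}

For every demand $(S,T,\kappa)$ and every $i\in I$, take $\kappa$ disjoint $S$-$T$-paths in $F/\Pp_i$. Lift each to an $S$-$T$-walk in $G$, as follows. Choose an edge of $F$ for each edge of the path, a vertex of $S$ in its first part, and a vertex of $T$ in its last part. Each part on the path now has an entry and an exit vertex; join them through the center by their two $i$-spokes. Let $F'$ be the union of all these walks.

For a fixed demand there are $\kappa|I|$ walks, and each pair $(i,y)$ is used by at most one of them. By $(\ast)$, a ball of radius $r$ meets at most $|I|+pM$ of these walks, which gives i). It also meets at most $4hM$ of the spokes used for all demands together. Each spoke consists of two geodesics, which gives ii).
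\end{proof}

We now apply the lemma twice in a row.

\begin{lemma}\label{lem:twice}
Let $0<p\leq1$, $N\geq\max(2,1/p)$, and let $h\geq1$ be an integer. There are integers $M$, $m\geq h$, $\ell=1800m^2d$, and
\[R_0=\Oh\bigl(d\,h^3p^{-5}\log N\,\log^4(hp^{-1}\log N)\bigr)\]
such that the following holds. If all balls of radius $R_0$ have at most $N$ vertices, then there are partitions $\Pp_1,\ldots,\Pp_M$ of $V(G)$, with every part in a ball of radius $R_0$, that have the following property. For every nonempty $I\subseteq[M]$ and at most $h$ demands satisfied by $G/\Pp_i$ for all $i\in I$, there is an $(m,\ell)$-sparse subgraph $F$ with
\[\cov_{20m\ell}(F;S,T)\geq\frac{\kappa}{(1+pM/|I|)(1+p)}\qquad\text{for each of the demands }(S,T,\kappa).\]
\end{lemma}

\begin{proof}
For large integer constants $c_1$ and $c_2$, chosen in this order, put
\begin{gather*}
M=M(N,p),\qquad N_2=c_2(hp^{-1}\log N)^5,\qquad M_2=M(N_2,p),\qquad m=c_1hM_2,\\
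r_2=20m\ell,\qquad r_1=60r_2M_2,\qquad R_0=60r_1M.
\end{gather*}
Then $R_0=\Oh(dm^3M_2M)$ is as claimed. Apply Lemma~\ref{lem:thin} to $G$ with $N$ and $r_1$. It gives the partitions and, for any $I$ and demands, a subgraph $F_1$. Every $\ell/3$-scattered subset of $V(F_1)$ has
\[\Oh(hMr_1/\ell)=\Oh(h^2MM_2^2)=\Oh(h^2p^{-3}\log N\log^2N_2)\]
vertices in each ball of radius $r_1=60r_2M_2$. This is at most $N_2$ if $c_2$ is large.

So Lemma~\ref{lem:thin} applies to $F_1$ with $N_2$ and $r_2$. The parts of the new partitions lie in balls of radius $r_1$. By Observation~\ref{obs:quotient}, all $M_2$ quotients satisfy the demands $(S,T,\cov_{r_1}(F_1;S,T))$. Using all of them, we get a subgraph $F$ with the stated bound on $\cov_{r_2}$. It is $(\Oh(hM_2),\ell)$-sparse, hence $(m,\ell)$-sparse if $c_1$ is large.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:approx}]
Apply Lemma~\ref{lem:twice} with $h=1$, $p=\varepsilon/3$, and $3N$ in place of $N$. If $c$ is large, then $R_0\leq R$. Let $\kappa=\cov_R(G;S,T)$. By Observation~\ref{obs:quotient}, every $G/\Pp_i$ satisfies $(S,T,\kappa)$. Take $I=[M]$ and apply Lemma~\ref{lem:sparse}~i) to the resulting subgraph. We get a $d$-scattered family of at least $\kappa/(1+p)^2\geq\kappa/(1+\varepsilon)$ $S$-$T$-paths. If it has at most $k-1$ members, then $\kappa\leq(1+\varepsilon)(k-1)$.
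\end{proof}

\subsection{Excluding a fat grid}

To express large treewidth through demands, we need terminals that are well connected in many quotients at once. We choose them at random. The uncrossing below is the standard one behind the matroid of a tangle~\cite{RS10}.

\begin{lemma}\label{lem:free}
Let $b\geq1$ be an integer and $\mu$ be a probability measure on the vertices of a graph $\Gamma$. Suppose that for every $Z\subseteq V(\Gamma)$ with $|Z|\leq2b$, some component $C(Z)$ of $\Gamma-Z$ has measure more than $1/2$. Call a sequence of vertices \emph{free} if, for every such $Z$, at most $|Z|$ of its terms lie outside $C(Z)$. Then a sequence of $b$ independent samples from $\mu$ is free with probability at least $2^{-b}$.
\end{lemma}

\begin{proof}
Fix a free sequence with fewer than $b$ terms. It suffices to show that it stays free with probability at least $1/2$ when a sample is appended. Let $o(U)$ be the number of its terms outside $U$. Call $Z$ \emph{tight} if $o(C(Z))=|Z|$. The empty set is tight, and tight sets have size less than $b$. Choose a tight $Z$ with $C=C(Z)$ inclusion-wise minimal.

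Let $Z'$ be tight and $C'=C(Z')$. Let $Z_\cap,Z_\cup\subseteq Z\cup Z'$ be the open neighborhoods of $C\cap C'$ and $C\cup C'$. By submodularity, $|Z_\cap|+|Z_\cup|\leq|Z|+|Z'|$. Since $C(Z\cup Z')\subseteq C\cap C'$, we have $C(Z_\cap)\subseteq C\cap C'$ and $C(Z_\cup)=C\cup C'$. Hence
\[|Z|+|Z'|=o(C\cap C')+o(C\cup C')\leq o(C(Z_\cap))+o(C(Z_\cup))\leq|Z_\cap|+|Z_\cup|.\]
Equality holds throughout, so $Z_\cap$ is tight, and minimality gives $C\subseteq C'$. Thus appending any vertex of $C$ keeps the sequence free.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:grid}]
Suppose the $t\times t$ grid is not a $d$-fat minor of $G$. By Proposition~\ref{prop:grid}, there is $w=t^{\Oh(1)}$ such that all $d$-fat minors of $G$ have treewidth less than $w$. Let $b=15w$, $p=2^{-b}$, and $h=4^b$. Apply Lemma~\ref{lem:twice} with $\max(N,2^b)$ in place of $N$, so that $R_0=\Oh_t(d\log N\,(\log\log N)^4)$. By Proposition~\ref{prop:sep}, and since $c_t$ may be taken large, it suffices to show that every probability measure $\mu$ on $V(G)$ has a balanced separator covered by $2b$ balls of radius $R_0$.

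Suppose $\mu$ has none. Then Lemma~\ref{lem:free} applies to each $G/\Pp_i$ with the induced measure. By averaging, there are a sequence $v_1,\ldots,v_b\in V(G)$ and a set $I\subseteq[M]$ with $|I|\geq pM$ such that the sequence is free in $G/\Pp_i$ for all $i\in I$. For disjoint $J,J'\subseteq[b]$ of size $5w$, consider the demand
\[\bigl(\{v_j:j\in J\},\ \{v_j:j\in J'\},\ 5w\bigr).\]
It is satisfied by $G/\Pp_i$ for $i\in I$, because $C(Z)$ meets both sets whenever $|Z|<5w$. Lemmas~\ref{lem:twice} and~\ref{lem:sparse}~ii) now give a $d$-fat minor $Q$ and a map $\psi$ such that, for all these $J,J'$, there are at least $5w/4>w$ disjoint paths in $Q$ between the images of the two sets.

On the other hand, $Q$ has a set $Z$ of at most $w$ vertices such that each component of $Q-Z$ contains $\psi(v_j)$ for at most $b/2$ indices $j$. Group the indices by these components, with indices mapped into $Z$ forming singleton groups. As all groups have size at most $b/2$, they can be split into two families with at least $b/3=5w$ indices each. The set $Z$ meets all paths between the images of the two families, a contradiction.
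\end{proof}

\section{Coarse Menger's Conjecture with polylogarithmic radius}

We now prove Theorem~\ref{thm:main}. We may assume $2\leq k\leq n$. With $c_0$ from Lemma~\ref{lem:cluster} and a large integer constant $c_3$, define
\begin{gather*}
M_0=\lceil c_0\log n\rceil,\qquad C=4(M_0+9)+1,\qquad p=\frac1{100C},\qquad M=\lceil c_0p^{-1}\log(n/p)\rceil,\\
q=\lceil\log k\rceil,\qquad m=c_3qM,\qquad\ell=1800m^2d,\qquad r=20m\ell,\\
\rho=3rM_0,\qquad s=100\rho,\qquad R=400sM+3s.
\end{gather*}
Then $M=\Oh(\log^2n)$ and $R=\Oh(dm^3M_0M)=\Oh(d\log^3k\log^9n)$. Throughout the section we assume that
\begin{equation}\label{eq:hyp}
\cov_R(G;S,T)\geq k.
\end{equation}
By Lemma~\ref{lem:sparse}~i), it suffices to find an $(m,\ell)$-sparse subgraph $F$ with $\cov_r(F;S,T)\geq k$.

It is convenient to let every $S$-$T$-walk begin with an extra step from a formal vertex $\src$ and end with an extra step to a formal vertex $\snk$. These two vertices belong to no ball and to no subgraph of $G$, and they do not affect distances.

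\subsection{Cores and batches}

We apply Lemma~\ref{lem:cluster} twice, with $X=Y=V(G)$. First we use it with parameters $(1,2r,n)$ in place of $(p,\gamma,N)$ and keep one of the shifts, called the \emph{fine shift}. Under it, there are at most $M_0+1$ $2r$-contenders at each vertex, and each vertex is within distance $2rM_0\leq\rho-r$ of its winner.

Next we use it with parameters $(p,400s,n/p)$ and obtain shifts $\delta_1,\ldots,\delta_M$. For $i\in[M]$ and $y\in V(G)$, consider the set of vertices at which the score of $y$ under $\delta_i$ exceeds all other scores by more than $200s$. If this set is nonempty, we call it an \emph{$i$-core} with center $y$. It contains every geodesic from its vertices to $y$, so it is connected, and it lies in $\Ball(y,400sM)$. The difference of two scores changes by at most $2$ along an edge, so the $i$-cores are $200s$-scattered.

We say that $i$ is \emph{clean at $x$} if $\Ball(x,100s)$ lies in an $i$-core. This holds whenever $\delta_i$ has just one $400s$-contender at $x$. Hence
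\begin{equation}\label{eq:clean}
\text{at every vertex, all but at most $M/(100C)$ indices are clean.}
\end{equation}

A \emph{batch} is a sequence $(\Ww_1,\ldots,\Ww_M)$, where each $\Ww_i$ is a family of $k$ $S$-$T$-walks, such that:
\begin{enumerate}[label=(B\arabic*),nosep]
\item If $i$ is clean at $x$, then at most one walk of $\Ww_i$ meets $\Ball(x,30s)$, and its subwalk between the first and the last visit to this ball is a geodesic.
\item Every ball of radius $r$ meets at most $C$ walks of $\Ww_i$, and $\bigcup\Ww_i$ is $(c_4C,\ell)$-sparse.
\end{enumerate}
Here $c_4$ is an absolute constant, independent of $c_3$, that comes from the proof of Lemma~\ref{lem:reroute}. The union of a batch is $(\Oh(M),\ell)$-sparse. Indeed, in a given ball of radius $4\ell$, each index clean at its center contributes $\Oh(1)$ scattered vertices by (B1). The other indices contribute $\Oh(M)$ in total, by \eqref{eq:clean} and (B2).

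\subsection{Hubs and ports}

Fix a batch $\Bb=(\Ww_1,\ldots,\Ww_M)$. For a vertex $x$, let $I(x)$ be the set of indices $i$ that are clean at $x$ and for which a walk of $\Ww_i$ meets $\Ball(x,r)$. Call $x$ \emph{heavy} if $|I(x)|\geq0.9M$. Let $H$ be an $s$-net of the set of heavy vertices; its elements are the \emph{hubs}. A vertex is \emph{guided} if it is within distance $\rho$ of a heavy vertex. To start the construction we also allow $\Bb$ to be empty, in which case no vertex is heavy.

We will use a consequence of the triangle inequality. If a geodesic has vertices in $\Ball(x,r)$, $\Ball(y,r)$, and $\Ball(z,r)$, in this order and possibly equal, then
\begin{equation}\label{eq:line}
\dist(x,z)\geq\dist(x,y)+\dist(y,z)-6r.
\end{equation}

\begin{lemma}\label{lem:hubs}
Every ball of radius $2s$ contains at most $8$ hubs. For every guided vertex $v$, at most two hubs $u$ satisfy $\dist(v,u)\leq\dist(v,H)+s/5$.
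\end{lemma}

\begin{proof}
The sets $I(x)$ of any nine heavy vertices have a common element. So by (B1), for any nine or fewer heavy vertices in a ball of radius $2s$, one geodesic passes within distance $r$ of all of them. For nine hubs, two of the corresponding vertices of the geodesic would be at distance at least $8(s-2r)>4s+2r$, which is impossible.

Now suppose that three hubs satisfy the inequality, and let $x$ be heavy with $\dist(v,x)\leq\rho$. One geodesic passes within distance $r$ of $x$ and of the three hubs. Two of the hubs, say $u_1$ and then $u_2$, are passed on the same side of $x$. By \eqref{eq:line},
\[\dist(v,u_2)\geq\dist(v,u_1)+s-6r-2\rho>\dist(v,H)+s/5,\]
a contradiction.
\end{proof}

We give each vertex $v$ a set of \emph{ports} $\Pi(v)$. If $v$ is guided, let
\[\Pi(v)=\{u\in H:\dist(v,u)\leq\dist(v,H)+s/10\}.\]
Otherwise, the only port of $v$ is the winner at $v$ under the fine shift. So every vertex has one or two ports. Fix a geodesic from $v$ to each of its ports, and call these the \emph{spokes} of $v$. Spokes have length at most $1.2s$.

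If $v$ has one port, we denote it by both $\pin(v)$ and $\pout(v)$. Suppose $\Pi(v)=\{u,w\}$ with $u\neq w$. For each of the at least $0.8M$ indices $i\in I(u)\cap I(w)$, a single walk of $\Ww_i$ meets $\Ball(u,r)$ and $\Ball(w,r)$. By (B1) and \eqref{eq:line}, all its visits to one of these balls precede all its visits to the other. Name the ports so that $\Ball(u,r)$ comes first for at least $0.4M$ of these indices, and put $\pin(v)=u$ and $\pout(v)=w$. We then call $u$ a \emph{predecessor} of $w$, and $w$ a \emph{successor} of $u$. Note that $s<\dist(u,w)\leq2.4s$.

\begin{lemma}\label{lem:port}
Let $z$ be heavy and $u$ be a hub nearest to $z$. If $\dist(v,z)\leq\rho$, or if a spoke of $v$ meets $\Ball(z,r)$, then $u\in\Pi(v)$.
\end{lemma}

\begin{proof}
In the first case $v$ is guided and $\dist(v,u)\leq\rho+\dist(z,H)\leq2\rho+\dist(v,H)$, as required. In the second case $v$ is guided as well, since spokes of other vertices have length at most $\rho-r$. Let the spoke lead to the hub $w$. Then
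\[\dist(v,u)\leq\dist(v,z)+\dist(z,w)\leq\dist(v,w)+2r.\]
If $w$ is a hub nearest to $v$, this gives $u\in\Pi(v)$. Otherwise $v$ has two ports and $\dist(v,u)\leq\dist(v,H)+s/5$, so $u$ is one of them by Lemma~\ref{lem:hubs}.
\end{proof}

\subsection{The Rerouting Lemma}

\begin{lemma}[Rerouting Lemma]\label{lem:reroute}
Let $\Bb$ be a batch or be empty, and define heavy vertices, hubs, and ports from $\Bb$. Then there is a batch $(\Ww'_1,\ldots,\Ww'_M)$ with the following property. Let $z$ be heavy, $u$ be a hub nearest to $z$, and $i\in[M]$. Then every walk of $\Ww'_i$, with at most one exception, is a concatenation of subwalks such that each subwalk meeting $\Ball(z,r)$ has length at most $3s$, and either starts at a successor of $u$ or ends at a predecessor of $u$.
\end{lemma}

\begin{proof}
Consider the following walks, called \emph{legs}, where $\leadsto$ stands for a spoke:
\begin{enumerate}[label=(\alph*),nosep]
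\item $\src\to v\leadsto\pin(v)$, for $v\in S$;
\item $\pout(v)\leadsto v\to\snk$, for $v\in T$;
\item $\pout(v)\leadsto v\to v'\leadsto\pin(v')$, for each ordered pair of adjacent vertices $v,v'$; and
\item $\pin(v)\leadsto v\leadsto\pout(v)$, for each $v$ with two ports.
\end{enumerate}
Legs have length at most $3s$. Form a digraph on $\src$, $\snk$, and all ports, with one arc for each leg, from its first vertex to its last. Fix $i\in[M]$. For each $i$-core $K$, identify the set $\Pi(K)=\bigcup_{v\in K}\Pi(v)$ to a single node. These sets are disjoint, as the $i$-cores are $200s$-scattered. Call the resulting digraph $D_i$.

An $S$-$T$-path $v_0,\ldots,v_j$ in $G$ gives the directed walk
\[\src,\ \pin(v_0),\ \pout(v_0),\ \pin(v_1),\ \ldots,\ \pout(v_j),\ \snk\]
in $D_i$, once repetitions are ignored. The vertices of $G$ that have a port in a given node of $D_i$ lie in one ball of radius $R$, centered at that port or at the center of the core. So by \eqref{eq:hyp} and Menger's Theorem, $D_i$ has $k$ internally disjoint directed $\src$-$\snk$-paths.

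We turn these into walks by replacing arcs with their legs. Suppose a path passes through a node $\Pi(K)$, the preceding leg ends at the port $w$, and the next leg starts at the port $w'$. Choose $v,v'\in K$ with $w\in\Pi(v)$ and $w'\in\Pi(v')$. Insert a \emph{crossing}, which consists of the spoke from $w$ to $v$, a path from $v$ to $v'$ called the \emph{bridge} of $K$, and the spoke from $v'$ to $w'$. There is one exception. If the preceding leg is of type (a) for a vertex of $K$, we take that vertex as $v$, omit the leg and the first spoke, and start the crossing with the step $\src\to v$. Legs of type (b) are treated symmetrically.

To define the bridge, give each edge $e$ of $G$ the weight $2^{\dist(e,K)/\ell}$, and take a $v$-$v'$-path of minimum weight. Let $\Ww'_i$ be the resulting family of $k$ walks.

\begin{claim}\label{cl:bridge}
The bridge of $K$ stays within distance $\rho-r$ of $K$ and is $(\Oh(1),\ell)$-sparse.
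\end{claim}

\begin{proof}
As $K$ is connected, the bridge has weight less than $n$. So it stays within distance $\ell\log n+1\leq\rho-r$ of $K$.

Consider its subpath $P$ between the first and the last visit to some ball $\Ball(x,4\ell)$, and let $\omega=2^{\dist(x,K)/\ell}$. A geodesic between the ends of $P$ has length at most $8\ell$ and lies in $\Ball(x,8\ell)$. Hence $P$ has weight at most $8\ell\cdot2^8\omega$. Edges inside $\Ball(x,5\ell)$ have weight at least $2^{-5}\omega$, so $P$ has $\Oh(\ell)$ of them. Given an $\ell/3$-scattered subset of $V(P)\cap\Ball(x,4\ell)$, each of its vertices but the last is followed on $P$ by $\ell/3$ such edges before the next one is reached. So the subset has size $\Oh(1)$.
\end{proof}

\begin{claim}
The family $\Ww'_i$ satisfies \textup{(B1)} and \textup{(B2)}.
\end{claim}

\begin{proof}
Suppose $\Ball(x,100s)$ lies in the $i$-core $K$. If a leg meets $\Ball(x,90s)$, then the vertices $v$ and $v'$ in its definition lie in $K$. Such a leg gives a loop of $D_i$ or is omitted, so it is not used. Every spoke of a crossing shares an end with a used leg, so it avoids $\Ball(x,30s)$. So do the bridges of other cores, by Claim~\ref{cl:bridge}. Thus only the bridge of $K$ can meet $\Ball(x,30s)$. Any two vertices of this ball are joined by a geodesic inside $K$, where all edges have the minimum weight $1$. Hence the bridge is a geodesic between its first and last visit. This proves (B1).

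Now consider any ball $\Ball(x,r)$. If a spoke meets it, then its port is either a hub in $\Ball(x,2s)$ or, by Observation~\ref{obs:contender}, a $2r$-contender at $x$ under the fine shift. By Lemma~\ref{lem:hubs}, there are at most $M_0+9$ such ports. The paths in $D_i$ are internally disjoint, so $\Ww'_i$ uses spokes leading to a given port at most four times. Also, at most one bridge meets the ball. So all visits of $\Ww'_i$ to the ball lie on at most $C$ occurrences of spokes and bridges. As $4\ell\leq r$ and each spoke or bridge is $(\Oh(1),\ell)$-sparse, (B2) follows.
\end{proof}

Finally, let $z$ and $u$ be as in the statement. At most one of the $k$ paths uses the node of $D_i$ that contains $u$. Take the walk of any other path, and split it into its legs and crossings.

Suppose its crossing of a core $K$ meets $\Ball(z,r)$. Then a spoke of a vertex of $K$ meets this ball or, by Claim~\ref{cl:bridge}, a vertex of $K$ is within distance $\rho$ of $z$. Lemma~\ref{lem:port} gives $u\in\Pi(K)$, a contradiction.

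Suppose one of its legs meets $\Ball(z,r)$, on a spoke of a vertex $v$. Then $u\in\Pi(v)$ by Lemma~\ref{lem:port}, but $u$ is not an end of the leg. So the leg is not of type (d). If the spoke is $\pout(v)\leadsto v$, then $u=\pin(v)\neq\pout(v)$, and the leg starts at a successor of $u$. If the spoke is $v\leadsto\pin(v)$, then $u=\pout(v)\neq\pin(v)$, and the leg ends at a predecessor of $u$.
\end{proof}

\subsection{The final proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Obtain a batch $\Bb_0$ by applying Lemma~\ref{lem:reroute} with $\Bb$ empty. For $0\leq t<q$, obtain $\Bb_{t+1}$ by applying the lemma to $\Bb_t$. For each such $t$, each hub $w$ of $\Bb_t$, and each $i\in I(w)$, fix a \emph{tether}: a geodesic of length at most $r$ from $w$ to a walk in the $i$-th family of $\Bb_t$.

Let $F$ be the union of $\Bb_0,\ldots,\Bb_q$ and all tethers. For each $t$, a ball of radius $4\ell$ meets the tethers of at most one hub. So $F$ is $(\Oh(qM),\ell)$-sparse, and hence $(m,\ell)$-sparse if $c_3$ is large. It remains to prove that $\cov_r(F;S,T)\geq k$.

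Suppose instead that $U=\bigcup_{z\in Z}\Ball(z,r)$ meets all $S$-$T$-paths of $F$, where $|Z|\leq k-1$. Split $U$ into disjoint sets $U_z\subseteq\Ball(z,r)$. Let $A$ consist of $\src$ and all vertices reachable from $S$ in $F-U$. For a walk $P$ of one of the batches, or a subwalk of it, let
\[\flux_z(P)=\#\{\text{steps of $P$ from $A$ to $U_z$}\}-\#\{\text{steps of $P$ from $U_z$ to $A$}\}.\]
Every step with exactly one end in $A$ has its other end in $U$. So if $P$ leads from $a$ to $b$, then
\begin{equation}\label{eq:flux}
\sum_{z\in Z}\flux_z(P)=\mathbf 1_A(a)-\mathbf 1_A(b).
\end{equation}
For a whole walk the sum is $1$, so we can \emph{charge} the walk to one $z$ with $\flux_z(P)>0$. Let $f_t(z)$ be the number of walks of $\Bb_t$ charged to $z$, divided by $M$. By \eqref{eq:clean}, (B1), and (B2),
\begin{equation}\label{eq:load}
\sum_{z\in Z}f_t(z)=k\qquad\text{and}\qquad f_t(z)\leq1.01\quad\text{for all }z\in Z.
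\end{equation}
Let $Z_0$ be the set of those $z\in Z$ that are at distance more than $10s$ from $Z\setminus\{z\}$.

\begin{claim}\label{cl:crowded}
For every $t$, we have $\sum_{z\in Z_0}(f_t(z)-1)\geq1$.
\end{claim}

\begin{proof}
Join two elements of $Z\setminus Z_0$ if they are at distance at most $10s$. This graph has no isolated vertices, so its vertices can be partitioned into stars with at least two vertices each. Consider a star with center $z$ and $g\geq2$ vertices. If $i$ is clean at $z$, then by (B1) at most one walk of the $i$-th family is charged to a vertex of the star. Otherwise at most $gC$ walks are, by (B2). So the sum of $f_t$ over the star is at most $1+0.01g\leq g$. By \eqref{eq:load}, the sum in the claim is at least $k-|Z|\geq1$.
\end{proof}

\begin{claim}\label{cl:alternate}
If $z\in Z_0$, $t<q$, and $f_t(z)\geq0.95$, then $f_{t+1}(z)\leq1$.
\end{claim}

\begin{proof}
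Heavy vertices, hubs, and ports refer to $\Bb_t=(\Ww_1,\ldots,\Ww_M)$. Let $J$ be the set of indices $i$ that are clean at $z$ and for which a walk of $\Ww_i$ is charged to $z$. Indices that are not clean at $z$ contribute at most $0.01$ to $f_t(z)$, so $|J|\geq0.94M$. In particular, $z$ is heavy. Let $u$ be a hub nearest to $z$. We show that all predecessors of $u$ are in $A$, and no successor of $u$ is in $A$.

Let $w$ be a predecessor of $u$. Since $\dist(z,u)\leq\min(s,\dist(z,w))$ and $s<\dist(u,w)\leq2.4s$, we have $s/2\leq\dist(z,w)\leq3.4s$. As $z\in Z_0$, the tethers of $w$ avoid $U$. Since $|J|+0.4M>M$, there is $i\in J\cap I(u)\cap I(w)$ such that the unique walk $P\in\Ww_i$ meeting $\Ball(z,30s)$ visits $\Ball(w,r)$ before $\Ball(u,r)$. This walk is charged to $z$. Let $a$ be the end on $P$ of the tether for $w$ and $i$.

All visits of $P$ to $\Ball(z,r)$ come strictly after $a$. Otherwise (B1) and \eqref{eq:line} would give $\dist(z,u)\geq\dist(z,w)+s-6r$, contrary to the choice of $u$. Let $P'$ be the subwalk of $P$ from $a$ to the vertex that follows the last such visit. By (B1), the vertices of $P'$ in $G$ lie in $\Ball(z,5s)$, so $P'$ avoids the other balls. As $\flux_z(P')=\flux_z(P)>0$, equation \eqref{eq:flux} gives $a\in A$. The tether lies in $F-U$, so $w\in A$.

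If $w$ is a successor of $u$, we argue symmetrically. Now all visits to $\Ball(z,r)$ come strictly before $a$, and we take $P'$ from the vertex preceding the first visit to $a$. Then \eqref{eq:flux} gives $a\notin A$, and hence $w\notin A$.

Now apply the property from Lemma~\ref{lem:reroute} to a family of $\Bb_{t+1}$, and take any walk other than the exceptional one. Each of its subwalks from that lemma that meets $\Ball(z,r)$ has length at most $3s$, so it avoids the other balls. It also starts outside $A$ or ends in $A$. By \eqref{eq:flux}, its flux at $z$ is at most $0$. So the walk is not charged to $z$. Thus each family has at most one walk charged to $z$.
\end{proof}

Fix $z\in Z_0$ and write $e_t=f_t(z)-1$. By \eqref{eq:load}, $e_t\leq0.01$. By Claim~\ref{cl:alternate}, if $e_{t+1}>0$, then $e_t<-0.05$, and so $2^te_t+2^{t+1}e_{t+1}<0$. Pairing each positive term other than $e_0$ with the negative term before it, we get $\sum_{t=0}^q2^te_t\leq0.01$. Summing over $Z_0$ and using Claim~\ref{cl:crowded},
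\[2k-1\leq2^{q+1}-1\leq\sum_{t=0}^q2^t\sum_{z\in Z_0}(f_t(z)-1)\leq0.01\,|Z_0|<k.\]
This contradiction shows that $\cov_r(F;S,T)\geq k$. By Lemma~\ref{lem:sparse}~i), $G$ has $k$ $S$-$T$-paths pairwise at distance more than $d$.
\end{proof}

\end{document}
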